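\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\calA}{\mathcal A}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\bL}{\mathbf L}
\newcommand{\del}{\partial}
\newcommand{\IH}{I\!H}
\newcommand{\um}{\overline{\mathfrak m}}
\newcommand{\lm}{\underline{\mathfrak m}}
\newcommand{\abs}{\mathrm{abs}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{Harmonic forms on Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact Alexandrov space without boundary. We show that its maximal and minimal $L^2$ de Rham cohomologies, and hence the associated spaces of harmonic forms, are its upper and lower middle perversity intersection cohomologies. The Hodge Laplacians have discrete spectrum, with lower bounds for the positive eigenvalues which depend only on the dimension, curvature bound, volume and diameter. When $X$ is a Witt space the two extensions of $d$ coincide. For the minimal extension, the identification and the discreteness were proved by Lott under a local bi-Lipschitz hypothesis which is not known to hold in general. The proof here uses no model for the metric near the singular set.
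\end{abstract}

\section{Introduction}
Cheeger's theorem \cite{Ch}, that the $L^2$ harmonic forms on a space with conic singularities compute intersection cohomology, set the pattern for Hodge theory on singular spaces. Hunsicker and Mazzeo \cite{HM} worked out this theory for edges, with all polynomial weights and both canonical boundary conditions, and the elliptic theory for iterated edges is developed in \cite{ALMP}. In these settings the metric near the singular set is quasi-isometric to an explicit model, and the Poincar\'e lemma is proved by integrating along the rays of a cone. Valette's results on subanalytic sets \cite{Va} likewise rest on a Lipschitz conic structure. The problem of understanding the Hodge Laplacian on more general stratified spaces is raised in \cite{HM}. Its main difficulty is that the spaces which arise in geometry seldom come with a model.

The class we study is defined by a curvature inequality. Alexandrov spaces, that is, finite dimensional spaces with curvature bounded below \cite{BGP}, include cone manifolds with angles at most $2\pi$, convex hypersurfaces, quotients of compact manifolds by compact groups of isometries, and limits of manifolds with a lower sectional curvature bound. Perelman showed that they are topologically stratified and locally homeomorphic to cones \cite{Pe1}, \cite{Pe2}. Their metric singularities can be dense, however, and it is not known whether the conical charts can be made bi-Lipschitz. (Perelman announced a Lipschitz stability theorem which would imply this, but to our knowledge no proof has appeared; see \cite{Ka}.)

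The Laplacian on functions on such a space was studied by Kuwae, Machigashira and Shioya \cite{KMS}. The closest work to ours is that of Lott \cite{Lo}. He defined a Laplacian on forms by closing up $d$ on Lipschitz forms and, assuming that bi-Lipschitz conical charts exist, proved that it has compact resolvent and that its kernel is an intersection homology group. We remove this assumption.

Let $X$ be a compact $n$-dimensional Alexandrov space without boundary, $n\ge 2$. The almost regular points form a Lipschitz Riemannian manifold $M\subset X$ of full measure. The differential on $L^2\Omega^*(M)$ has a maximal and a minimal closed extension. We write $H^*_{\max/\min}(X)$ for their cohomologies, $\Delta_{\abs/\rel}$ for their Laplacians and $\calH^*_{\abs/\rel}(X)$ for the nullspaces of these. Lott's operator is $\Delta_{\rel}$. As in \cite{HM}, the upper middle perversity $\um$ retains the cohomology of the link of a stratum of codimension $c$ in degrees $j<c/2$, and $\lm$ is the dual perversity. Our main result is the

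\medskip
\noindent{\bf Theorem:} (\S 5.1, Theorem \ref{th:hodge}) {\it For every compact Alexandrov space $X$ without boundary,
\[
\calH^j_{\abs}(X)\cong H^j_{\max}(X)\cong \IH^j_{\um}(X),\qquad
\calH^j_{\rel}(X)\cong H^j_{\min}(X)\cong \IH^j_{\lm}(X).
\]}

\noindent In particular the dimensions of the spaces of harmonic forms are topological invariants. The estimates in the proof are uniform, and they also give the

\medskip
\noindent{\bf Theorem:} (\S 5.2, Theorem \ref{th:spec}) {\it The operators $\Delta_{\abs}$ and $\Delta_{\rel}$ have compact resolvent. If $X$ has curvature at least $-1$, volume at least $v$ and diameter at most $D$, then their $l$-th positive eigenvalues satisfy $\lambda_l\ge\kappa\, l^{2/n}$, where $\kappa=\kappa(n,v,D)>0$.}

\medskip
\noindent The two extensions differ in general, as one sees from the spherical suspension of $\mathbb{CP}^2$. The counterpart of the uniqueness criterion in \cite{HM} is the

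\medskip
\noindent{\bf Theorem:} (\S 5.3, Theorem \ref{th:witt}) {\it If $X$ is a Witt space, then $d_{\max}=d_{\min}$.}

\medskip
\noindent Thus every oriented Witt Alexandrov space of even dimension carries a canonical self-adjoint signature operator with compact resolvent.

The proof is an induction over the strata, using Perelman's stability theorem and the packing estimates of Li and Naber \cite{LN}. A neighbourhood of a stratum $Z$, with $Z$ removed, is cut into Whitney boxes. These are indexed by a net in $Z\times(0,\infty)$, the hyperbolic filling of $Z$. On each box the inductive hypothesis gives a Poincar\'e inequality, and this reduces the equation $du=\eta$ to a weighted $\ell^2$ problem for cochains on the filling, one for each cohomology class of the link. For classes of degree less than $c/2$ we solve this problem by summing from large scales to small ones. For the others we convert cochains into chains by Poincar\'e duality and sum in the opposite direction. These two summations replace the two radial integrals of the conic Poincar\'e lemma.

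A class of degree $c/2$ on the link fails to be square integrable only logarithmically, so we cannot afford any loss when comparing the links at different scales. We show that, apart from a bounded number of changes, passing from one scale to the next acts on the cohomology of the link through a finite group.

Several of the tools come from elsewhere. The principle that quantitative topology and volume bounds imply Poincar\'e inequalities is due, for functions on manifolds, to Semmes \cite{Se}. We use hyperbolic fillings as in \cite{BS} and \cite{BP}, bounded primitives on hyperbolic spaces as in \cite{Mi}, a version of the coarse Poincar\'e duality of \cite{KK}, and Weil's double complex \cite{We}. That the geometry at a point changes at only boundedly many scales is also observed in \cite{LN}. We prove the versions of these statements which we need.

\section{Hodge-de Rham theory for Alexandrov spaces}
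In this section we collect the background and state the local result from which the theorems above follow.

\subsection{Strata and stability}
Fix $n\geq 2$ and $v>0$. Let $\calA$ be the class of complete $n$-dimensional Alexandrov spaces without boundary, of curvature at least $-1$, in which $\vol\, B(x,r)\ge vr^n$ for all $x$ and all $r\le1$. By the Bishop--Gromov inequality, bounds on the volume and diameter of a compact space place it in such a class. The class $\calA$ is preserved by rescaling by factors at least $1$, and its pointed elements form a compact set in the Gromov--Hausdorff topology. Constants $C$ depend only on $n$, $v$ and parameters chosen earlier. We use the following facts.

\begin{itemize}
\item[i)] {\it Conical structure} \cite{Pe2}. Every point has a neighbourhood homeomorphic to $\RR^k\times C(\Sigma)$, in which it corresponds to $(0,o)$. Here $C(\Sigma)$ is the open cone with vertex $o$ over a compact, possibly empty, MCS space (one in which, inductively, all points have conical neighbourhoods). Let $S_k$ be the set of points at which the largest possible exponent is at most $k$. The sets $\emptyset=S_{-1}\subset S_0\subset\dots\subset S_n=X$ are closed and topologically invariant, and $S_k\setminus S_{k-1}$ is a $k$-manifold. A neighbourhood $V\cong\RR^k\times C(\Sigma)$ of a point of this stratum will be called a {\it $k$-chart}. In it $S_k$ is $\RR^k\times\{o\}$, and the strata of $V\setminus S_k\cong\RR^{k+1}\times\Sigma$ are products.

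\item[ii)] {\it Strained points} \cite{BGP}, \cite{OS}, \cite{Pe2}. For small fixed $\delta$, the set $M$ of $(n,\delta)$-strained points is an open Lipschitz manifold, with a measurable Riemannian metric which induces the Hausdorff measure. No point of $S_k$ is $(k+1,\delta)$-strained. Since $X$ has no boundary, no point of $X\setminus M$ is $(n-1,\delta')$-strained if $\delta'$ is small enough.

\item[iii)] {\it Packing} \cite{LN}. If $s\le r\le1$, an $s$-separated subset of $B(x,r)$ consisting of points which are not $(k+1,\delta)$-strained has at most $C(r/s)^k$ elements. (Such points lie in the quantitative singular sets $S^k_{\epsilon,t}$ of \cite{LN} for all $t\le1$.) This applies to $S_k$, and with exponent $n-2$ to $X\setminus M$. In particular $S_{n-1}=S_{n-2}$.

\item[iv)] {\it Stability} \cite{Pe1}, \cite{Ka}. Let $(X_i,x_i)\to(X,x)$ in $\calA$, and let $\Omega\ni x$ be open and bounded. For large $i$ there are open embeddings $\Phi_i:\Omega\to X_i$ such that $d(\Phi_ix,x_i)\to0$ and $d(\Phi_iy,\Phi_iy')\to d(y,y')$ uniformly. If $X$ is compact they may be taken to be homeomorphisms $X\to X_i$.
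\end{itemize}

We call any sequence as in iv) a sequence of {\it stability maps}. Such maps preserve the strata, and the image of a ball $B(y,r)\subset\Omega$ contains $B(\Phi_iy,r-o(1))$.

\begin{definition}
Given $k$, a pair $(x,s)$ with $x\in S_k$ and $s>0$ is $L$-deep if the rescaled space $(Ls)^{-1}X$ lies in $\calA$ and $d(x,S_{k-1})\ge Ls$.
\end{definition}

\begin{lemma}\label{le:chart}
There is an $L_0$ such that, if $(x,s)$ is $L_0$-deep, then some $k$-chart $V$ satisfies $B(x,s)\subset V\subset B(x,L_0s)$.
\end{lemma}
\begin{proof}
Otherwise take counterexamples $(x_i,s_i)$ for $L_0=i$, rescaled so that $is_i=1$. By stability, a limit point $x$ lies in $S_k\setminus S_{k-1}$. The image under $\Phi_i$ of a $k$-chart at $x$ contained in $B(x,1/2)$ has the required property for large $i$.
\end{proof}

\subsection{Maximal and minimal domains}
Forms take their values in a local system $E$ on the top stratum $X\setminus S_{n-1}$, which is either trivial or the orientation system. Both are preserved by homeomorphisms, and we omit $E$ from the notation. We refer to \cite{Te} for forms on Lipschitz manifolds and to \cite{BL} for Hilbert complexes.

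For $U\subset X$ open, let $\calL^j(U)$ be the space of $j$-forms $\omega$ on $U\cap M$ such that $\omega$ and its distributional derivative on $U\cap M$ are square integrable over every compact subset of $U$. This is a complex of fine sheaves on $X$. A {\it Lipschitz form} is locally a finite sum of terms $f_0\,df_1\wedge\dots\wedge df_j$ with the $f_i$ Lipschitz on $X$; if $E$ is twisted, we require its support to lie in the top stratum. Let $\calL_{\min}\subset\calL$ consist of the forms which are locally limits, in the graph norm, of Lipschitz forms supported in $M$. For compact $X$, the domains of $d_{\max}$ and $d_{\min}$ are $\calL(X)$ and $\calL_{\min}(X)$. The Hodge star identifies the adjoint of $d_{\max}$ with $d_{\min}$, with the two choices of $E$ interchanged.

\begin{lemma}\label{le:stokes}
Every Lipschitz form $\beta$ lies in $\calL_{\min}$. If $\beta$ has compact support, then $\int d(\omega\wedge\beta)=0$ for every $\omega\in\calL$ of complementary degree and coefficients. The same holds on $X\times(0,\infty)$.
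\end{lemma}
\begin{proof}
By iii), the $s$-neighbourhood of $X\setminus M$ has volume $O(s^2)$ in any bounded set. Multiplying $\beta$ by cutoffs at distance $s$ from $X\setminus M$ therefore gives a family which is bounded in the graph norm and converges weakly to $\beta$.
\end{proof}

In particular $d_{\min}$ is the operator of \cite{Lo}, and neither extension depends on $\delta$.

\subsection{Intersection cohomology}
We call a complex of sheaves $\calS$ in nonnegative degrees an {\it intersection complex} if it resolves a local system on the top stratum and satisfies the following at each point $x$ of a stratum of codimension $c\geq2$:
\begin{equation}\label{eq:axioms}
\begin{array}{ll}
\calH^j(\calS)_x=0 & \mbox{for } j\ge c/2,\\[2pt]
\calH^j(\calS)_x\to\varinjlim_{U\ni x} H^j(U\setminus S_{n-c};\calS)\ \mbox{ is bijective} & \mbox{for } j<c/2 .
\end{array}
\end{equation}
Such a complex is determined in the derived category by its local system, and a morphism between two of them is determined by its restriction to the top stratum. Let $\calP$ be Deligne's intersection complex with coefficients $E$, so that $H^*(X;\calP)=\IH^*_{\um}(X)$. See \cite{GM} and \cite{Bo} for these facts and those in the next paragraph, and \cite{HS} for locally conical spaces.

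Let $V$ be a $k$-chart, $k<n$. A {\it core} of $V$ is a subset $O\times\Sigma\subset V\setminus S_k$ with $O\subset\RR^{k+1}$ bounded, open and convex. Since $\calP$ is constant along $\RR^{k+1}$, the space
\[
H=H^*(V\setminus S_k;\calP)=H^*(\Sigma;\calP)
\]
is finite dimensional, and restriction to a core or to a smaller $k$-chart is an isomorphism. Thus $H$ is the stalk of a local system on the stratum. Deligne's construction over $\ZZ$ gives a lattice in $H$, and open embeddings act on these local systems, preserving the lattices.

To keep track of uniformity we use sequences. Given stability maps $\Phi_i:\Omega\to X_i$, define a complex of sheaves on $\Omega$ by
\[
\bL(U)=\Big\{(\omega_i):\ \omega_i\in\calL(\Phi_iU),\ \ \sup_i\int_{\Phi_iK}|\omega_i|^2+|d\omega_i|^2<\infty\ \mbox{ for all compact }K\subset U\Big\}.
\]
These sheaves are fine, because the transported open covers admit uniformly Lipschitz partitions of unity. The next two sections prove the

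\begin{theorem}\label{th:local}
For every sequence of stability maps in $\calA$, the complex $\bL$ is an intersection complex with coefficients $E\otimes\ell^\infty$.
\end{theorem}

The proof is by descending induction on $k$, and the inductive hypothesis is used in the following form.

\begin{lemma}\label{le:bdd}
Suppose that Theorem \ref{th:local} holds on the complement of $S_k$. Then $\calL\simeq\calP$ there, for every space in $\calA$. Let $U$ be a core of a $k$-chart $V$, or $V\setminus S_k$; if $k=-1$, let $U$ be any chart or a compact space. Then $(\omega_i)\mapsto(\Phi_i^*[\omega_i])$ identifies $H^*(\bL(U))$ with the space of bounded sequences in $H^*(U;\calP)$.
\end{lemma}
\begin{proof}
The $i$-th term is a direct summand of $\bL$, so it is an intersection complex. The complex $\calP\otimes\ell^\infty$ satisfies (\ref{eq:axioms}), since the cohomology of the compact links commutes with direct sums. Hence it is isomorphic to $\bL$, and evaluation at $i$ corresponds to evaluation on $\ell^\infty$, as one checks on the top stratum. For each $U$ in the list, $H^*(U;\calP\otimes\ell^\infty)=H^*(U;\calP)\otimes\ell^\infty$.
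\end{proof}

\section{Preparations for the Poincar\'e lemma}
This section is concerned only with real cochains associated to one stratum. Fix $k$, allowing $k=n$, and suppose that $(x_0,1)$ is $L$-deep, with $L$ large. By Lemma \ref{le:chart}, $B(x_0,L/L_0)$ lies in a $k$-chart $V\subset B(x_0,L)$. Put $Z=V\cap S_k$.

\subsection{The hyperbolic filling}
Give $F=Z\times(0,\infty)$ the metric of \cite{BS},
\[
d_F\big((x,s),(y,t)\big)=2\log\frac{d(x,y)+\max(s,t)}{\sqrt{st}} .
\]
Near $(x,s)$ this is bi-Lipschitz to $s^{-1}$ times the product metric. For $m\in\ZZ$ choose a maximal $2^{-m}$-separated set $N_m\subset Z$ containing $x_0$. The points $(x,2^{-m})$ with $x\in N_m$ are said to have {\it level} $m$. Together they form a net $\calN\subset F$, which we order.

Let $K_R$ be the simplicial complex whose simplices are the subsets of $\calN$ of diameter at most $R$. Its local complexity is bounded in terms of $R$, by packing. The level of a simplex is that of its first vertex. A uniformly Lipschitz partition of unity $\{\phi_w\}_{w\in\calN}$, with $\phi_w$ supported near $w$, defines a map $\phi:F\to K_{R_0}$ for a fixed $R_0$.

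We use the following convention. Put $F(\ell)=\{(x,s): d(x,x_0)\le\ell,\ s\le\ell\}$, and note that the $R$-neighbourhood of $F(\ell)$ lies in $F(C_R\ell)$. Each construction below turns data over some $F(\ell')$ into data over $F(\ell)$, with $\ell'$ determined by $\ell$, and only boundedly many constructions are made. We fix the region on which the conclusion is wanted, work backwards, and choose $L$ last. Then all points of $F$ which occur are as deep as required, and their levels are bounded below. We usually omit the regions from the notation.

Chains and cochains are alternating and may have infinite support. Let $|\alpha|_m$ be the $\ell^2$ norm of the part of $\alpha$ of level $m$. For a cochain of degree $a$, put
\[
\|\alpha\|_m=2^{m(a-k/2)}|\alpha|_m .
\]
This scales like the $L^2$ norm of an $a$-form on $Z$. A linear operator is {\it controlled} if its matrix entries are bounded, and vanish between simplices more than a bounded distance apart.

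\subsection{The cone operator}
For each $m$ choose a $C2^m$-Lipschitz partition of unity $\{\chi_{x,m}\}_{x\in N_m}$ on $Z$, with $\chi_{x,m}$ supported in $B(x,2^{1-m})$ and equal to $1$ on $B(x,2^{-m-2})$. For a vertex $w=(y,2^{-m'})$ set
\[
p_mw=w\quad\mbox{if } m'\le m,\qquad p_mw=\sum_{x}\chi_{x,m}(y)\,(x,2^{-m})\quad\mbox{if } m'>m .
\]
Writing simplices as wedge products, we extend $p_m$ multiplicatively to a chain map. For $\tau=w_0\wedge\dots\wedge w_q$, with the vertices in order, define
\[
h_m\tau=\sum_{i=0}^q(-1)^i\,p_mw_0\wedge\dots\wedge p_mw_i\wedge p_{m+1}w_i\wedge\dots\wedge p_{m+1}w_q .
\]
Then $\del h_m+h_m\del=p_{m+1}-p_m$.

\begin{lemma}\label{le:cone}
Let $\tau$ be a $q$-simplex of $K_R$ with first vertex $(y,2^{-m'})$. Then $h_m\tau$ vanishes for $m>m'+C$. Otherwise it is supported within distance $C$ of $(y,2^{-m})$ and has $\ell^1$ norm at most $C2^{q(m-m')}$. On $q$-chains of level $m'$,
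\begin{equation}\label{eq:schur}
\|h_m\|_{\ell^2\to\ell^2}\le C\,2^{(q-k/2)(m-m')} .
\end{equation}
\end{lemma}
\begin{proof}
For $m>m'+C$ each term has a repeated vertex. For $|m-m'|\le C$ the claims are clear. For $m<m'-C$, the vectors $p_mw_i$ differ from one another by $O(2^{m-m'})$ in $\ell^1$, and so do the $p_{m+1}w_i$. By alternation, each term of $h_m\tau$ is then $O(2^{q(m-m')})$. By packing, at most $C2^{k(m'-m)}$ simplices of level $m'$ contribute to a given simplex, so (\ref{eq:schur}) follows from Schur's test.
\end{proof}

\subsection{Poincar\'e duality}
\begin{lemma}\label{le:pd}
For every $R\geq R_0$ there are $R'$ and controlled operators
\[
P:C^a(K_{R'})\to C_{k+1-a}(K_{R_0}),\qquad Q:C_{k+1-a}(K_R)\to C^a(K_R),
\]
and $G:C^a(K_{R'})\to C^{a-1}(K_R)$, defined for $a\le n+1$, such that
\[
\del P=P\delta,\qquad \delta Q=Q\del,\qquad \alpha-QP\alpha=\delta G\alpha+G\delta\alpha\quad\mbox{on }K_R .
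\]
For each vertex $w$, the transpose $Q^tw$ is a cocycle which takes the value $1$ on the fundamental class $\phi_*[F]$.
\end{lemma}
\begin{proof}
By Lemma \ref{le:chart}, each ball of bounded radius in $F$ lies in an open set $O\cong\RR^{k+1}$ of bounded diameter. Thus $F$ is a uniformly contractible manifold, and we orient it using $V$.

{\it Step 1: $\phi_*[F]$ is represented by an integral cycle with bounded coefficients.} By packing, a unit ball of $F$ is covered by $C\epsilon^{-k-1}$ balls of radius $\epsilon$. Hence in each simplex of dimension greater than $k+1$, the image of $\phi$ misses an interior ball of definite radius. Project radially from these balls, starting in the top dimension and repeating. This deforms $\phi$, within simplices, to a $C$-Lipschitz map into the $(k+1)$-skeleton.

The coefficient of a $(k+1)$-simplex is now the degree of a $C$-Lipschitz map $F\to S^{k+1}$ which is constant outside a ball of bounded radius. Such degrees are bounded. Indeed, given a sequence of such maps, rescale and transport them to a limit space by stability maps. A subsequence converges uniformly, and along it the degree is eventually constant. Call the resulting cycle $z_F$.

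{\it Step 2: cochains with bounded support.} For each $R$, uniform contractibility gives a map $g:K_R\to F$, constructed over successive skeleta, which fixes the vertices and sends simplices to sets of bounded diameter. For some $R^+$ depending only on $R$, the map $\phi g$ is linearly homotopic in $K_{R^+}$ to the inclusion.

Let $\gamma$ be a cocycle on $K_{R^+}$ supported in a bounded ball, and suppose that $\deg\gamma\ne k+1$ or $\gamma(z_F)=0$. Then $\phi^*\gamma$ vanishes in $H^*_c(O)$ for a suitable $O$. Pulling back by $g$, we find that $\gamma|_{K_R}=\delta\beta$ with $\beta$ supported in a larger bounded ball.

The map $g\phi$ is at bounded distance from the identity. By uniform contractibility it is chain homotopic to the identity with bounded displacement, so it has degree one. Pulling back a generator of $H^{k+1}_c(O)$ by $g$ therefore gives, near any given vertex, a cocycle $\gamma$ on $K_R$ with $\gamma(z_F)=1$.

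Both problems are linear systems of bounded size with bounded integer coefficients. There are finitely many such systems, so the solutions can be chosen with uniform bounds.

{\it Step 3: the operators.} We construct the transposes. Choose parameters $R_{(0)}>\dots>R_{(n+2)}=R$ with $R_{(a)}\geq R_{(a+1)}^+$. Let $Q^tw$ be a cocycle on $K_{R_{(0)}}$, supported near $w$, with value $1$ on $z_F$. For an $a$-simplex $\tau$ of $K_R$, Step 2 lets us solve $\delta Q^t\tau=Q^t\del\tau$ on $K_{R_{(a)}}$, by induction on $a$. Finally restrict everything to $K_R$.

Let $P^t$ be the cap product with $z_F$, with signs chosen to make it a chain map. Then $P^tQ^t$ is a controlled chain map which preserves the augmentation. If $w_0$ is the first vertex of $\tau$, the recursion
\[
G^t\tau=w_0\wedge(\tau-P^tQ^t\tau-G^t\del\tau)
\]
defines a controlled homotopy between it and the inclusion.
\end{proof}

\subsection{Primitives of cocycles}
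\begin{proposition}\label{pr:scalar}
For every $R$ there is an $R'$ such that the following hold on $K_R$, for each cocycle $\alpha$ of degree $a\leq n$ on $K_{R'}$.
\begin{itemize}
\item[a)] If $a\ge1$, then $\alpha=\delta\mu$ with
\[
\|\mu\|_m\le C\sum_{m'\le m+C}2^{-m'}\|\alpha\|_{m'} .
\]
If $a\ge2$, then also $\sup|\mu|\le C\sup|\alpha|$.
\item[b)] If $\sum_m\|\alpha\|_m^2<\infty$, then $\alpha=\delta\mu$ with
\[
\|\mu\|_m\le C\sum_{m'\ge m-C}2^{-m'}\|\alpha\|_{m'} .
\]
When $a=0$ this means that $\alpha=0$.
\end{itemize}
\end{proposition}
\begin{proof}
Suppose that the conclusion is wanted over $F(\ell)$. Choose $m_0$ with $2^{-m_0}$ much larger than $\ell$, and put $h=\sum_{m\ge m_0}h_m$. On finite chains, $\del h+h\del=I-p_{m_0}$.

a) The map $p_{m_0}$ sends all vertices in $F(\ell)$ to $(x_0,2^{-m_0})$, so it kills simplices of positive dimension. Hence $\mu=\alpha\circ h$ is a primitive. The first estimate is the transpose of (\ref{eq:schur}) with $q=a-1$. The second follows from the $\ell^1$ bounds in Lemma \ref{le:cone}, which are summable in $m$ when $q\ge1$.

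b) Enlarge $R$ so that $h$ maps chains of $K_{R_0}$ into $K_R$, and apply Lemma \ref{le:pd}. The chain $y=P\alpha$ has dimension $q=k+1-a$, and it is a cycle over some $F(\ell')$ with $\ell'$ much larger than $2^{-m_0}$. Let $y_N$ be the part of $y$ over $F(\ell')$ of level at most $N$. Then
\[
y_N=\del hy_N+h\del y_N+p_{m_0}y_N .
\]
The last term lives at levels at most $m_0$, away from $F(\ell)$. The chain $\del y_N$ is supported near the frontier of $F(\ell')$ and near level $N$. The operator $h$ does not carry the first of these parts to $F(\ell)$. By (\ref{eq:schur}), the second contributes at a fixed level $m$ at most
\[
C\,2^{(k/2-a)(m-N)}\max_{|m'-N|\le C}|\alpha|_{m'}\le C_m\max_{|m'-N|\le C}\|\alpha\|_{m'} ,
\]
which tends to zero. Again by (\ref{eq:schur}), $hy_N$ converges to a chain $z$ with
\[
2^{m(a-1-k/2)}|z|_m\le C\sum_{m'\ge m-C}2^{-m'}\|\alpha\|_{m'} .
\]
Thus $y=\del z$ near $F(\ell)$, and $\mu=Qz+G\alpha$ is the required primitive.
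\end{proof}

\section{Poincar\'e lemma}
We keep the notation and the convention of \S 3.

\subsection{The top stratum}
Let $k=n$. The space is a topological manifold near $x_0$, though its metric may still be very singular.

\begin{proposition}\label{pr:top}
Let $\eta$ be a closed $L^2$ form of degree $j$ on $B(x_0,L)$. On $B(x_0,1)$, $\eta$ is constant if $j=0$, while if $j\ge1$ then $\eta=du$ with $u\in\calL_{\min}$ and $\|u\|\le C\|\eta\|$.
\end{proposition}
\begin{proof}
Trivialize $E$ on $V$. For a cochain $\gamma$ define the Whitney form
\[
W\gamma=\sum\gamma(w_0,\dots,w_a)\,\phi_{w_0}\,d\phi_{w_1}\wedge\dots\wedge d\phi_{w_a}
\]
on $F$, so that $dW=W\delta$. Let $W_m\gamma$ be its restriction to $Z\times\{2^{-m}\}$. For any $L^2$ form $\omega$ of degree $j$, define a $j$-cochain by
\[
(A\omega)(\tau)=\pm\int_F\omega\wedge WQ^t\tau .
\]
By Lemma \ref{le:stokes}, the signs can be chosen so that $A$ is a chain map on $\calL$. If the first vertex of $\tau$ is $(x,s)$, then $|(A\omega)(\tau)|\le Cs^{j-n/2}\|\omega\|_{L^2(B(x,Cs))}$. Hence $\|A\omega\|_m\le C\|\omega\|$, and the chain maps $J_m=W_mA$ satisfy
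\begin{equation}\label{eq:Jloc}
\|J_m\omega\|_{L^2(B(x,s))}\le C\|\omega\|_{L^2(B(x,Cs))},\qquad s=2^{-m}.
\end{equation}

The cocycle $A1$ is constant. To find its value, take a vertex $w$ of such high level that $WQ^tw$ is supported in a bi-Lipschitz chart of $M\times(0,\infty)$. There the integral is evaluation on the fundamental class, so $A1=1$ and $J_m1=1$.

By (\ref{eq:Jloc}) a subsequence of the $J_m$ converges weakly to a bounded operator $J$ from forms on $B(x_0,L)$ to forms on $B(x_0,1)$. Also by (\ref{eq:Jloc}), $\|[J_m,f]\|\le C2^{-m}\,\mathrm{Lip}(f)$. Thus $J$ commutes with Lipschitz functions and with $d$, and $J1=1$. By induction on $j$,
\[
J(f_0\,df_1\wedge\dots\wedge df_j)=f_0\,dJ(f_1\,df_2\wedge\dots\wedge df_j)=f_0\,df_1\wedge\dots\wedge df_j .
\]
These forms span a dense subspace, so $J$ is restriction.

If $j=0$, each $J_m\eta$ is constant, and hence so is $\eta$. If $j\ge1$, Proposition \ref{pr:scalar}a gives $A\eta=\delta\mu$ with $\|\mu\|_m\le C\|\eta\|$ for all $m$. Then $J_m\eta=dW_m\mu$, where the $W_m\mu$ are Lipschitz forms of norm at most $C\|\eta\|$. Let $u$ be a weak limit of these.
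\end{proof}

After rescaling, this proves Theorem \ref{th:local} on the top stratum.

\subsection{The cohomology of the link at different scales}
For the rest of this section let $k\le n-2$ and $c=n-k$, and assume that Theorem \ref{th:local} holds on the complement of $S_k$. Write $\rho=d(\cdot,S_k)$ and $H=H^*(V\setminus S_k;\calP)$. For $w=(x,s)\in F$ and a $j$-form $\eta$, define the Whitney boxes and the scale invariant norms
\[
U_w(T)=\{y:\ d(y,x)<Ts,\ \rho(y)>s/T\},\qquad \|\eta\|_{w,T}=s^{j-n/2}\|\eta\|_{L^2(U_w(T))}.
\]

\begin{lemma}\label{le:box}
There is a $T_0\geq 16$ with the following properties. For each $T\ge T_0$ there are $T'$ and $C$ such that, for all sufficiently deep $w$:
\begin{itemize}
\item[a)] $U_w(T_0/2)$ contains a core, and there is a core between $U_w(T)$ and $U_w(T')$. Consequently a closed form on $U_w(T')$ represents on $U_w(T)$ a unique element of $H$, which we call its class. We define $|\sigma|_w$ to be the infimum of $\|\eta\|_{w,T_0}$ over the closed forms representing $\sigma\in H$ on $U_w(T_0)$.
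\item[b)] Suppose that the $w_i=(x_i,s_i)$ are sufficiently deep and $(s_i^{-1}X_i,x_i)$ converges, with stability maps $\Phi_i$ defined on a sufficiently large ball. Then the norms $|\Phi_{i*}\sigma|_{w_i}$ are uniformly equivalent to a fixed norm. Moreover $\dim H\le C$.
\item[c)] Each $\sigma\in H$ is represented on $U_w(T)$ by a form with $\|\eta\|_{w,T}\le C|\sigma|_w$. A closed form $\eta$ on $U_w(T')$ with class zero has a primitive on $U_w(T)$ with $\|u\|_{w,T}\le C\|\eta\|_{w,T'}$.
\end{itemize}
\end{lemma}
\begin{proof}
A sequence of counterexamples to a) or c), with depths and constants tending to infinity, subconverges after rescaling to a space in which $w=(x,1)$ is $L$-deep for every $L$. In that space, by Lemma \ref{le:chart}, each box is relatively compact in a core and each core is relatively compact in a box. Stability maps send cores to cores and almost preserve boxes. This proves a), and the bound on $\dim H$ follows in the same way.

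For b), apply a) to the limit, which is as deep as the $w_i$. Lemma \ref{le:bdd} on a core containing $U_w(2T_0)$ shows that a fixed class has bounded representatives, which is the upper bound. On a core inside $U_w(T_0/2)$, it shows that bounded closed forms have bounded classes, which is the lower bound.

For c), apply Lemma \ref{le:bdd} to a core in the limit containing $U_w(2T)$. By b), classes of norm $1$ form a bounded sequence, so they have bounded representatives. A bounded sequence of closed forms with vanishing classes is exact in $\bL$, so it has bounded primitives.
\end{proof}

By c), the norms at two points of $F$ a bounded distance apart are uniformly equivalent. Iterating this would lose a power of the ratio of the scales. The next lemma shows that there is no loss.

\begin{lemma}\label{le:scales}
There is a $C$ such that, if $(x,t)$ is sufficiently deep and $s\le t$, then
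\[
C^{-1}|\sigma|_{(x,t)}\le|\sigma|_{(x,s)}\le C|\sigma|_{(x,t)}\qquad\mbox{for all }\sigma\in H .
\]
\end{lemma}
\begin{proof}
It suffices to treat dyadic scales. Define the distortion of an interval of integers to be the best constant of equivalence between the norms $|\cdot|_{(x,2^{-m})}$ at its two ends. This is submultiplicative, and bounded for intervals of length one. Suppose that there are pointed spaces $(X_i,x_i)$ and intervals $I_i$ whose depths and distortions tend to infinity. Put $X_i^m=(2^mX_i,x_i)$, and fix a metric for the pointed Gromov--Hausdorff topology.

{\it Step 1: reduction to a cone.} Fix $\epsilon>0$. Cut $I_i$ into subintervals by starting a new one as soon as $X_i^m$ is more than $\epsilon$ away from the space at which the current one began. We claim that the number of subintervals is bounded independently of $i$. If not, a diagonal subsequence yields limits $Y_1,Y_2,\dots$ with $Y_l$ and $Y_{l+1}$ at least $\epsilon$ apart.

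By the curvature bound, contraction along geodesics towards $x_i$ gives in the limit noncontracting maps $Y_l\to Y_{l'}$ for $l<l'$, which preserve the distance to the base point. Choose a subsequence along which $Y_l\to Y$ and $Y_{l+1}\to Y'$. There are then maps of the same kind $Y\to Y'$ and $Y'\to Y$. A noncontracting self-map of a compact metric space is a surjective isometry. Applying this to closed balls shows that $Y$ and $Y'$ are isometric as pointed spaces, which is a contradiction.

By the claim and a diagonal argument, we can replace the $I_i$ by subintervals, still with distortion tending to infinity, on which $X_i^m$ converges uniformly in $m$ to a single space $(Y,o)$. Their lengths tend to infinity, so $(Y,o)$ is isometric to $(2Y,o)$. It is therefore isometric to its tangent cone at $o$.

{\it Step 2: a finite group.} Let $H_Y$ be the link cohomology at $o$. The pair $(o,1)$ is arbitrarily deep, so the local system is trivial on every bounded part of the stratum. Let $\Gamma_\epsilon$ be the set of automorphisms of $H_Y$ induced by open embeddings $B(o,1/\epsilon)\to Y$ which move $o$, and change distances, by at most $\epsilon$.

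By Lemma \ref{le:box}b, applied to the constant sequence $Y$, the set $\Gamma_\epsilon$ is bounded for small $\epsilon$. Its elements preserve the lattice, so it is finite. These sets decrease with $\epsilon$, and so they all equal one finite set $\Gamma$ when $\epsilon$ is small. Since $\Gamma_\epsilon\Gamma_\epsilon\subset\Gamma_{4\epsilon}$, this set is a group. The dilations of $Y$ act trivially on $H_Y$, because they form a divisible group and the automorphism group of a lattice is residually finite.

{\it Step 3.} For $m\in I_i$ choose stability maps $\Phi_{i,m}$ from $Y$ to $X_i^m$, on balls of radius tending to infinity and with errors tending to zero, uniformly in $m$. Let $\iota_m$ be the induced isomorphism from $H_Y$ to the link cohomology at $x_i$. By Lemma \ref{le:box}b, $\iota_m$ and its inverse are uniformly bounded when the target has the norm $|\cdot|_{(x_i,2^{-m})}$.

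The composition of $\Phi_{i,m+1}^{-1}\Phi_{i,m}$ with the dilation by $1/2$ is almost an isometry of $Y$ fixing $o$. Hence $\iota_{m+1}^{-1}\iota_m\in\Gamma$ for large $i$, and so $\iota_{m'}^{-1}\iota_m\in\Gamma$ for all $m,m'\in I_i$. The distortion of $I_i$ is therefore bounded, contrary to assumption.
\end{proof}

Choose a homogeneous basis $\{\sigma_\nu\}$ of $H$, orthonormal for $|\cdot|_{(x_0,1)}$, and let $b_\nu=\deg\sigma_\nu$. By the last two lemmas, $|\sum a_\nu\sigma_\nu|_w$ is uniformly equivalent to $\max|a_\nu|$ for all $w\in F(\ell)$.

\subsection{Reduction to the filling}
The boxes $U_w(4)$, $w\in\calN$, cover the complement of $S_k$ near $x_0$, and for each $T$ the boxes $U_w(T)$ have bounded overlap. Choose a partition of unity $\psi_w$, with $\psi_w$ supported in $U_w(8)$ and $C/s$-Lipschitz when $w=(x,s)$.

For a simplex $\tau$ of $K_R$ put $U_\tau(T)=\bigcap_{w\in\tau}U_w(T)$. When $T$ is large, this set lies between $U_w(T/C_R)$ and $U_w(T)$ for each $w\in\tau$, so Lemma \ref{le:box} applies to it as well. A {\it double cochain} of bidegree $(a,b)$ is an alternating assignment of a form $\xi(\tau)\in\calL^b(U_\tau(T))$ to each $a$-simplex. We measure $\xi(\tau)$ in the scale invariant norm at the first vertex of $\tau$. The total differential is $\DD=\delta+(-1)^ad$. The formula
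\[
W\xi=\sum\psi_{w_0}\,d\psi_{w_1}\wedge\dots\wedge d\psi_{w_a}\wedge\xi(w_0,\dots,w_a)
\]
defines a map to forms which is local, is bounded in the scale invariant norms, and satisfies $dW=W\DD$. It sends the family of restrictions of a global form back to that form.

\begin{lemma}\label{le:LH}
For each $b\le n$ the following hold.
\begin{itemize}
\item[$(E_b)$] For $b_\nu\le b$ there is a closed form $\omega_\nu$ on $B(x_0,\ell)\setminus S_k$ which has class $\sigma_\nu$ on each box, with $\|\omega_\nu\|_{w,T}\le C_T$ for all $w$.
\item[$(Z_b)$] Fix $R$ and $T$. If $\xi$ has bidegree $(a,b)$, is defined on sufficiently large boxes, and satisfies $d\xi=0$ and $\delta\xi=0$, then on boxes of size $T$
\[
\xi=\sum_{b_\nu\le b}\alpha_\nu\,\omega_\nu+\DD\zeta .
\]
Here $\alpha_\nu$ is a real cocycle of degree $a+b-b_\nu$ on $K_R$, and all components of $\zeta$ have first degree at least $a$. The sizes of $\alpha_\nu$ and $\zeta$ at a simplex are bounded by $C$ times the largest size of $\xi$ within a bounded distance of it.
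\end{itemize}
\end{lemma}
\begin{proof}
Both statements are empty for $b=-1$, and we argue by induction.

Assume $(E_b)$ and $(Z_{b-1})$. By Lemmas \ref{le:box} and \ref{le:scales}, on smaller boxes
\[
\xi(\tau)=\sum_{b_\nu=b}\alpha_\nu(\tau)\,\omega_\nu+(-1)^ad\zeta_1(\tau),
\]
with the required bounds. The classes of the $\omega_\nu$ are independent and $\delta\xi=0$, so $\delta\alpha_\nu=0$. It follows that $\delta\zeta_1$, which has bidegree $(a+1,b-1)$, is killed by both $d$ and $\delta$. Since $\xi=\sum\alpha_\nu\omega_\nu+\DD\zeta_1-\delta\zeta_1$, applying $(Z_{b-1})$ to $\delta\zeta_1$ gives $(Z_b)$.

Now assume $(E_{b-1})$ and $(Z_{b-1})$, and let $\sigma$ be a basis element of degree $b$. Take $R$ and then the boxes large. By Lemmas \ref{le:box} and \ref{le:scales}, $\sigma$ has uniformly bounded representatives $\xi_0(w)$ on all the boxes, and $\delta\xi_0=d\xi_1$ with $\xi_1$ bounded. Then $\DD(\xi_0+\xi_1)=\delta\xi_1$ has bidegree $(2,b-1)$ and is killed by $d$ and $\delta$. By $(Z_{b-1})$ it equals $\sum\alpha_\nu\omega_\nu+\DD\zeta$, where the $\alpha_\nu$ are bounded cocycles of degree at least $2$. Proposition \ref{pr:scalar}a gives bounded primitives $\mu_\nu$ for them. Thus
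\[
\xi=\xi_0+\xi_1-\zeta-\sum\mu_\nu\omega_\nu
\]
is a bounded $\DD$-cocycle whose component of first degree zero is $\xi_0$. The form $\omega=W\xi$ is closed and has bounded scale invariant norms.

It remains to identify its class. Since $R$ and the boxes are large, $(\iota_w\xi)(\tau)=\xi(w\wedge\tau)$ is defined on $U_w(T_0)$ for every $\tau$ which contributes to $W$ there. On this box $\xi-\xi_0(w)=\DD\iota_w\xi$, so $\omega$ is cohomologous to $\xi_0(w)$. By Lemma \ref{le:box}a, this determines the class on all larger boxes too. This proves $(E_b)$.
\end{proof}

\subsection{The local calculation}
\begin{proposition}\label{pr:local}
\begin{itemize}
\item[a)] If $b_\nu<c/2$, then $\|\omega_\nu\|_{L^2(B(x_0,1))}\le C$.
\item[b)] Let $\eta$ be a closed $L^2$ form of degree $j$ on $B(x_0,L)$. If $j\ge c/2$, or if the class of $\eta$ in $H$ vanishes, then $\eta=du$ on $B(x_0,1)$ with $\|u\|\le C\|\eta\|$.
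\end{itemize}
\end{proposition}
\begin{proof}
Put $\theta_\nu=c/2-b_\nu$. At level $m$ there are at most $C2^{mk}$ boxes, and $\omega_\nu$ has squared $L^2$ norm at most $C2^{-m(n-2b_\nu)}$ on each. Hence
\begin{equation}\label{eq:omega}
\|\omega_\nu\|_{L^2(\rho\sim2^{-m})}\le C2^{-m\theta_\nu},
\end{equation}
which proves a).

For b), apply $(Z_j)$ to the restrictions of $\eta$, and then apply $W$. This gives
\begin{equation}\label{eq:dec}
\eta=\sum_\nu W(\alpha_\nu\omega_\nu)+dW\zeta,\qquad \|\rho^{-1}W\zeta\|\le C\|\eta\|,
\end{equation}
where $\alpha_\nu$ has degree $j-b_\nu$. Fix $\nu$ and drop it from the notation. If the first vertex of $\tau$ is $w=(x,s)$, then $|\alpha(\tau)|\le Cs^{j-n/2}\|\eta\|_{L^2(U_w(T'))}$. By bounded overlap, the numbers $e_m=2^{-m\theta}\|\alpha\|_m$ satisfy
\[
\sum_me_m^2\le C\|\eta\|^2 .
\]
If $\alpha=\delta\mu$, then $W(\alpha\omega)=dW(\mu\omega)$, and the $L^2$ norm of $W(\mu\omega)$ on $\{\rho\sim2^{-m}\}$ is bounded by the quantities $2^{-m'\theta}\|\mu\|_{m'}$ with $|m'-m|\le C$. We distinguish two cases.

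Suppose that $\theta>0$, so that $\theta\ge1/2$. If $\alpha$ has degree zero, then $j=b<c/2$ and $\alpha$ is a coefficient of the class of $\eta$, so it vanishes. Otherwise Proposition \ref{pr:scalar}a gives a primitive with
\begin{equation}\label{eq:in}
2^{-m\theta}\|\mu\|_m\le C\sum_{m'\le m+C}2^{-(m-m')\theta}\,2^{-m'}e_{m'} .
\end{equation}

Suppose that $\theta\le0$. Then $\sum\|\alpha\|_m^2<\infty$, and Proposition \ref{pr:scalar}b gives a primitive with
\begin{equation}\label{eq:out}
2^{-m\theta}\|\mu\|_m\le C\,2^{-m}\sum_{m'\ge m-C}2^{-(m'-m)(1-\theta)}e_{m'} .
\end{equation}

In both cases the right side has $\ell^2$ norm at most $C\|\eta\|$. Thus $u=W\zeta+\sum W(\mu_\nu\omega_\nu)$ has the stated bound, and $du=\eta$ off $S_k$. Since $S_k$ is disjoint from $M$, this says that $u\in\calL(B(x_0,1))$ and $du=\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}]
We verify (\ref{eq:axioms}) at a point $x\in S_k\setminus S_{k-1}$ of the limit space. By Lemma \ref{le:bdd}, the direct limit in (\ref{eq:axioms}) is the space of bounded sequences in $H^j$. For small $r$, all the pairs $(\Phi_ix,r)$ are $L$-deep, and the balls $B(\Phi_ix,Lr)$ lie in the images of a prescribed neighbourhood of $x$. The balls $B(\Phi_ix,r)$ contain the images of a fixed smaller neighbourhood.

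Apply Proposition \ref{pr:local} to each $X_i$ at scale $r$. Part b) gives the vanishing for $j\ge c/2$ and the injectivity for $j<c/2$. Part a), together with Lemma \ref{le:box}b, shows that a bounded sequence in $H^j$, $j<c/2$, is represented by a bounded sequence of closed $L^2$ forms. This is the surjectivity, and it completes the induction.
\end{proof}

\section{Hodge theory for compact Alexandrov spaces}
From now on $X$ is compact and has no boundary. We rescale it to have curvature at least $-1$.

\subsection{Harmonic forms}
\begin{theorem}\label{th:hodge}
The operators $d_{\max}$ and $d_{\min}$ have closed range, and
\[
\calH^j_{\abs}(X)\cong H^j_{\max}(X)\cong \IH^j_{\um}(X),\qquad
\calH^j_{\rel}(X)\cong H^j_{\min}(X)\cong \IH^j_{\lm}(X).
\]
\end{theorem}
\begin{proof}
By Theorem \ref{th:local} and Lemma \ref{le:bdd}, the fine complex $\calL$ is quasi-isomorphic to $\calP$. Hence $H^*_{\max}(X)\cong\IH^*_{\um}(X)$. This is finite dimensional, so $d_{\max}$ has closed range and each class has a unique harmonic representative \cite{BL}.

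The Hodge star intertwines $\Delta_{\rel}$ in degree $j$ with $\Delta_{\abs}$ in degree $n-j$, with the two choices of $E$ interchanged. Thus $d_{\min}$ has closed range, and $\calH^j_{\rel}$ is dual to $\IH^{n-j}_{\um}$ with the other coefficients. By Poincar\'e duality for intersection cohomology \cite{GM}, \cite{HS}, it is isomorphic to $\IH^j_{\lm}$.
\end{proof}

\subsection{The spectrum}
We first record a Poincar\'e inequality which holds on all small balls.

\begin{lemma}\label{le:ball}
There is an $L_1$ with the following property. If $X\in\calA$ and $L_1r\le1$, then the closed $L^2$ forms on $B(x,L_1r)$ have a closed subspace of codimension at most $L_1$, each element $\eta$ of which equals $du$ on $B(x,r)$ with $\|u\|\le L_1^2\,r\|\eta\|$.
\end{lemma}
\begin{proof}
Otherwise take counterexamples for $L_1=i$, rescaled so that $ir_i=1$, and pass to a limit $(X,x)$. Let $V\subset B(x,1/2)$ be a chart at $x$. The closed forms which are exact on $\Phi_iV$ have codimension at most $\dim H^*(V;\calP)$. By Lemma \ref{le:bdd}, they have primitives on $B(x_i,r_i)$ with $\|u\|\le C\|\eta\|$ for a fixed $C$. Since $i^2r_i\to\infty$, this is a contradiction.
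\end{proof}

\begin{theorem}\label{th:spec}
The operators $\Delta_{\abs}$ and $\Delta_{\rel}$ have compact resolvent. If $X$ has curvature at least $-1$, volume at least $v$ and diameter at most $D$, then their $l$-th positive eigenvalues satisfy $\lambda_l\ge\kappa\,l^{2/n}$, where $\kappa=\kappa(n,v,D)>0$.
\end{theorem}
\begin{proof}
Using the Hodge star, we need only consider $\Delta_{\abs}$. Let $B$ be the operator sending an exact form to its primitive of least norm. By the Hodge decomposition, it suffices to show that $B$ is compact and that its $l$-th singular value is at most $Cl^{-1/n}$.

First, $\|B\|\le C(n,v,D)$. Otherwise there is a sequence of spaces with exact forms of norm one whose least primitives have norms tending to infinity. A subsequence of the spaces converges, and Lemma \ref{le:bdd} with $U=X$ gives a contradiction.

Next let $r$ be small. Take a maximal $r$-separated set in $X$, with a $C/r$-Lipschitz partition of unity supported in the balls of radius $2r$ about its points. The nerve has at most $Cr^{-n}$ simplices. Form the double complex as in \S 4.3, with intersections of balls of radius $Tr$ in place of boxes, and let $\xi_0$ be the family of restrictions of a closed $j$-form $\eta$.

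Suppose that $\xi_a$ has been defined, depends linearly on $\eta$, and satisfies $d\xi_a=0$ and $\delta\xi_a=0$. We impose on $\eta$ the linear conditions that each $\xi_a(\tau)$ lie in the subspace of Lemma \ref{le:ball}. On smaller balls we then solve $(-1)^ad\zeta_a=\xi_a$, taking the primitive of least norm on each, and put $\xi_{a+1}=-\delta\zeta_a$. At the last step $\xi_j$ consists of $0$-forms, and the conditions force it to vanish.

Thus $\xi_0=\DD\sum\zeta_a$ and $\eta=dW\sum\zeta_a$. The cochain $\zeta_a$ gains a factor $r^{a+1}$ and $W$ loses $r^{-a}$ on it, so $\|W\sum\zeta_a\|\le Cr\|\eta\|$. We have imposed at most $Cr^{-n}$ conditions. Hence $B$ has norm at most $Cr$ on a subspace of codimension at most $Cr^{-n}$, for every small $r$. Together with the bound on $\|B\|$, this proves the theorem.
\end{proof}

\subsection{Closed extensions of $d$}
Recall that $X$ is a {\it Witt space}, for the coefficients $E$, if $H^{(c-1)/2}=0$ for the link cohomology $H$ of every stratum of odd codimension $c$.

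\begin{theorem}\label{th:witt}
If $X$ is a Witt space, then $d_{\max}=d_{\min}$.
\end{theorem}
\begin{proof}
It suffices to show, near each point, that closed forms lie in $\calL_{\min}$ and that exact forms have primitives in $\calL_{\min}$. Indeed, any $\omega\in\calL$ then differs locally from such a primitive of $d\omega$ by a closed form. On the top stratum both statements follow from Proposition \ref{pr:top}.

Assume that $\calL=\calL_{\min}$ off $S_k$, and work near a point of $S_k\setminus S_{k-1}$. For $u\in\calL$ put $\epsilon_m=2^m\|u\|_{L^2(\rho\sim2^{-m})}$. We claim that $u\in\calL_{\min}$ if $\epsilon_m=o(\sqrt m)$. Let $\chi_N$ rise from $0$ to $1$, linearly in $\log\rho$, between $\rho=2^{-2N}$ and $\rho=2^{-N}$. Then $\chi_Nu\in\calL_{\min}$, and
\[
\|d\chi_N\wedge u\|^2\le CN^{-2}\sum_{m=N}^{2N}\epsilon_m^2\longrightarrow0 ,
\]
which proves the claim.

The Witt condition says that no $\theta_\nu$ equals $1/2$. If $\theta_\nu\ge1$, then $\omega_\nu$ satisfies the criterion by (\ref{eq:omega}). The primitive in Proposition \ref{pr:local}b also satisfies it. For the term $W\zeta$ this follows from (\ref{eq:dec}), and for the terms with $\theta\le0$ from (\ref{eq:out}). For those with $\theta\ge1$, (\ref{eq:in}) gives $\epsilon_m\le C\sum_{m'\le m+C}e_{m'}=o(\sqrt m)$, since $(e_m)\in\ell^2$.

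Thus exact forms have primitives in $\calL_{\min}$. Every closed form is locally an exact form plus a combination of the $\omega_\nu$ with $\theta_\nu\ge1$, so it lies in $\calL_{\min}$ too.
\end{proof}

\end{document}
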